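\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\1}{\mathbf{1}}
\newcommand{\tr}{^{\mathrm{T}}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Lap}{\mathcal{L}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\journal{}

\begin{document}

\begin{frontmatter}

\title{PageRank Optimization by Edge Selection in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
PageRank scores the nodes of a directed graph by how often a random walk with restarts visits them. Cs\'aji, Jungers and Blondel proved that the score of a node can be maximized in polynomial time over all ways of switching $d$ designated edges on or off, even when the damping constant $c$ is part of the input. Their solution is a linear program, on which the fastest general solvers need at least quadratic time. We give a Las Vegas algorithm that, on a graph of size $m$, finds an $\varepsilon$-optimal selection in $m\,d^{19/22}\log(1/\varepsilon)\log^{O(1)}(m/c)$ expected arithmetic operations. In terms of $m$ alone, the exponent is $41/22<1.864$. The algorithm extends to all discounted Markov decision processes. Finally, we show that such processes reduce to PageRank optimization with only logarithmic overhead, so any further improvement of this exponent would apply to them as well.
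\end{abstract}

\end{frontmatter}

\section{Introduction}

The {\em PageRank} of a node \cite{BP} is the long-run frequency with which it is visited by a surfer who follows random links and, with probability $c$ in each step, restarts at a random node. Someone who controls a part of the links may want to choose them so as to promote a given page \cite{AL,KNV}. The same question arises when some links are unreliable and one wants sharp bounds on the PageRank of a page \cite{IT}. In both settings the undetermined links are called {\em fragile}.

Cs\'aji, Jungers and Blondel \cite{CJB} showed that this problem is solvable in polynomial time for an arbitrary set of fragile links, with $c$ and the restart distribution given as input. They turn it into a {\em stochastic shortest path} (SSP) problem, a kind of {\em Markov decision process} (MDP), and then into a linear program (LP). For $n$ nodes and $d$ fragile links they obtain the bound $O((n+d)^3\log(1/\varepsilon))$ for precision $\varepsilon$, and $O((n+d)^3L)$ for an exact solution, where $L$ is the binary size of the LP.

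Fercoq {\em et al}.\ \cite{FABG} extended polynomial solvability to linear utilities and local constraints. They also showed that value iteration takes nearly linear time if $c$ is a constant, but their bound grows in proportion to $1/c$. Hollanders, Delvenne and Jungers \cite{HDJ} conjectured that policy iteration is polynomial on this problem, although it is not polynomial on general MDPs \cite{Fea,ZY}.

The best bounds that depend only polylogarithmically on $1/c$ come from general LP solvers; see \cite{GST} for a recent account. An LP of dimension $N$ can be solved in time $N^{\omega+o(1)}\log(1/\varepsilon)$ \cite{CLS,JKZ}, where $\omega\geq2$ is the matrix multiplication exponent, for which the bound $\omega\leq 9/4$ has been announced \cite{OAw}. An MDP with $n$ states and $N$ actions can be solved in time $Nn+n^{2.5}$, up to logarithmic factors \cite{BLL}. A strongly polynomial algorithm for LP has also been announced \cite{OAlp}. On a sparse graph with $d=\Theta(n)$, all bounds of this kind that we know of are at least quadratic. For general sparse matrices, this is so even for a single linear system \cite{Kel}.

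In this paper we obtain a {\em subquadratic} bound. If the graph has $m$ nodes and edges in total, our algorithm performs
\[
m\,d^{19/22}\,\log(1/\varepsilon)\,\log^{O(1)}(m/c)
\]
arithmetic operations in expectation, and it is exact if $\log(1/\varepsilon)$ is replaced by $L$. Thus, up to logarithmic factors, optimizing over $d$ links costs no more than evaluating $d^{19/22}$ configurations. An analogous bound holds for every discounted MDP. We do not reach nearly linear time, but we show that doing so is equivalent to solving all discounted MDPs in nearly linear time.

Like Daitch and Spielman \cite{DS} in the case of network flows, we speed up the Newton steps of an interior point method. The difficulty is that the Newton matrix of an MDP is not a graph Laplacian. We precondition it by the Markov chain of the current randomized policy, and bound the resulting matrix by the hitting probabilities of the {\em time-reversed} chain. Stopping that chain at a suitable random set of states splits the matrix into a part of low rank and a part that can be sampled. Random terminal sets were used for undirected Laplacians by Durfee {\em et al}.\ \cite{DGGP}, and sets of low congestion by Axiotis, Madry and Vladu \cite{AMV}. We also borrow nested randomized preconditioning \cite{DMY}, entrywise sampling \cite{AM}, and Karmarkar's lazy updating of the Newton matrix \cite{Kar}.

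\section{Definitions and Preliminaries}

This section states the problem and collects the facts on SSP problems and linear systems that we need. Running time means the number of operations on real numbers (arithmetic, square roots, comparisons and biased coin tosses). We account for the errors of iterative solvers, but not for rounding in the operations themselves. The symbol $\|\cdot\|$ denotes the Euclidean or the spectral norm. Inequalities and logarithms of vectors are entrywise, and $\preceq$ is the semidefinite order.

\subsection{PageRank Optimization}

Consider a digraph $\mathcal G=(\mathcal V,\mathcal E)$, and let $Q$ be the row-stochastic matrix of the walk that follows a uniformly chosen outgoing edge. At {\em dangling} nodes, which have no such edge, one of two rules is applied: the walk stays in place, or it jumps according to a given distribution common to all dangling nodes. For a damping constant $c\in(0,1)$ and a stochastic personalization vector $z$, the PageRank vector is
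\begin{equation}\label{eq:pr}
\pi\tr=c\,z\tr\bigl(I-(1-c)Q\bigr)^{-1}.
\end{equation}
Given a set $\mathcal F\subseteq\mathcal E$ of fragile links, a {\em configuration} keeps (activates) some of them and deletes the rest. The other edges are {\em fixed}. We write $m=|\mathcal V|+|\mathcal E|$ and $d=|\mathcal F|\geq1$.

\begin{center}\small
\begin{tabular}{|lp{10.5cm}|}\hline
\multicolumn{2}{|l|}{\textsc{The Max-PageRank Problem}}\\
{\em Instance:} & $\mathcal G$, $\mathcal F$, $c$, $z$, a node $v$ and a precision $\varepsilon\in(0,1/2)$.\\
{\em Task:} & Find the largest value of $\pi(v)$ over all configurations, and a configuration attaining it, both up to an additive error $\varepsilon$.\\ \hline
\end{tabular}
\end{center}

\subsection{Stochastic Shortest Path Problems}

In an SSP problem each action $a$ belongs to a state $s(a)$. It has a cost $g_a$ and a substochastic row vector $P_a$ of transition probabilities, whose missing mass is the probability of termination. Let $A$ be the matrix with rows $e_{s(a)}\tr-P_a$. The {\em size} of the problem is the number of actions plus the number of nonzero transition probabilities. The problem is {\em binary} if every state has one or two actions, and the states with two are its {\em decision states}.

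Policies are stationary and may be randomized. We assume that we are given a {\em horizon} $h\geq2$, that is, an upper bound on the expected number of steps until termination, valid for all policies and starting states. If policy $\mu$ has transition matrix $Q$ and cost vector $g_\mu$, then $(I-Q)^{-1}$ is nonnegative with row sums at most $h$, and the cost-to-go is $J^\mu=(I-Q)^{-1}g_\mu$. Some deterministic policy minimizes all entries of $J^\mu$ at once. The optimal vector $J^*$ is characterized by Bellman's condition: $AJ^*\leq g$, with equality for at least one action of each state \cite{BT}. A policy is {\em $\varepsilon$-optimal} if $\|J^\mu-J^*\|_\infty\leq\varepsilon$.

For any vector $x$ we have $J^\mu-x=(I-Q)^{-1}(g-Ax)_\mu$. In particular, $Ax\leq g$ implies $x\leq J^*$. The {\em greedy} policy for $x$ minimizes $(g-Ax)_a$ in each state, and we let $\res(x)$ be the largest absolute value of these minima. Applying the identity to the greedy policy and to an optimal one shows that the former is $2h\res(x)$-optimal, and gives the first of the bounds
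\begin{equation}\label{eq:res}
\|J^*-x\|_\infty\leq h\res(x),\qquad \res(x)\leq2\,\|J^*-x\|_\infty .
\end{equation}
The second follows from Bellman's condition, since $\|Ax'\|_\infty\leq2\|x'\|_\infty$ for all $x'$.

\subsection{Linear Systems}

Consider an SSP problem of size $O(m)$ and horizon $h$. Put $\ell=C_0\log(mh)$ for a large constant $C_0$, and let $\Ot$ hide powers of $\ell$. A quantity is {\em moderate} if it is at most $(mh)^{O(1)}$. It is {\em negligible} if it can be made smaller than $(mh)^{-C}$, for any prescribed constant $C$, by adjusting the constants of the algorithm. The claims about randomized subroutines below hold except with negligible probability.

A matrix $B$ can be {\em applied in time $\tau$} if, given $x$, we can compute $Bx$ and $B\tr x$ in $\Ot(\tau)$ operations, with an error that is a negligible multiple of $\|x\|$. All matrices that we apply or invert will have moderate norm, and so will the inverses. Hence, a sum or product of a bounded number of them can be applied in the sum of their times.

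\begin{lemma}\label{lem:chain}
Let $Q$ be an explicitly given substochastic matrix with $O(m)$ rows and nonzero entries, such that $G=(I-Q)^{-1}$ has row sums at most $h$. Then $G$ can be applied in time $m$, and its diagonal can be estimated within a factor $3/2$ in $\Ot(m)$ operations.
\end{lemma}

\begin{proof}
The first claim is the M-matrix solver of \cite[Theorem 2]{AJSS}, run with the nearly linear time directed Laplacian solver of \cite{CKK}. For the second we follow \cite{SS,CKP}. Compute an approximation $\nu$ of $G\tr\1$ with $(I-Q)\tr\nu\geq\1/2$, so that $\nu\geq\1/2$. The symmetric part of $\diag(\nu)(I-Q)$ has nonpositive off-diagonal entries and nonnegative row sums. It therefore equals $U\tr U$ for an explicit $U$ with $O(m)$ nonzero entries, and $\|UGe_s\|^2=\nu_sG_{ss}$. By the Johnson--Lindenstrauss lemma, all these norms can be estimated by multiplying $UG$ from the left by a random sign matrix with $O(\ell)$ rows.
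\end{proof}

\begin{lemma}\label{lem:tools}
Let $B$ and $B'$ be positive definite.
\begin{enumerate}[(I)]
\item If $B\preceq B'\preceq\kappa B$ for a known $\kappa$, and $B$ and $B'^{-1}$ can be applied in time $\tau$, then $B^{-1}$ can be applied in time $\sqrt\kappa\,\tau$.
\item Let $B'=B+UV\tr$, where $U$ and $V$ have $k$ columns, and suppose that $U$, $V$ and $B^{-1}$ can be applied in time $\tau$. Then $V\tr B^{-1}U$ can be computed in $\Ot(k\tau)$ operations. Given this matrix, after $O(k^{5/2})$ further operations, $B'^{-1}$ can be applied in time $\tau+k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are classical; we check that they tolerate errors.

Part I: Let $r=(\sqrt\kappa-1)/(\sqrt\kappa+1)$. To solve $Bx=f$, iterate
\[
x_{j+1}=x_j+(1+r)^2B'^{-1}(f-Bx_j)+r^2(x_j-x_{j-1}).
\]
On each eigenspace of $B'^{-1}B$, both characteristic roots of this recurrence have modulus $r$. In the norm defined by $B'$, an error made $j$ steps earlier, including the initial one, is thus multiplied by $O((j+1)r^j)$. So $\Ot(\sqrt\kappa)$ steps suffice, and negligible errors remain negligible.

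Part II: By the Woodbury identity,
\[
B'^{-1}=B^{-1}-B^{-1}U\,(I+V\tr B^{-1}U)^{-1}\,V\tr B^{-1}.
\]
The $k\times k$ inverse takes $O(k^{5/2})$ operations \cite{BH,CW}. It equals $I-V\tr B'^{-1}U$, so its norm is moderate, and negligible errors in $V\tr B^{-1}U$ change it negligibly.
\end{proof}

We write $B\asymp B'$ if each matrix is $\preceq$ an absolute constant times the other. In that case Part I applies, after scaling, with $\kappa=O(1)$. By the triangle inequality,
\begin{equation}\label{eq:pert}
\|X-X'\|^2=O(\xi)\quad\Longrightarrow\quad \xi I+X\tr X\asymp\xi I+X'^{\mathrm T}X'.
\end{equation}
We also use Schur's test, by which $\|X\|^2$ is at most the largest absolute row sum of $X$ times the largest absolute column sum.

Finally, we need the matrix Bernstein inequality \cite[Theorem 1.6]{Tro}. Let $Z_i$ be independent, centered $k_1\times k_2$ matrices with $\|Z_i\|\leq r$, and let $\varsigma$ bound the norms of $\sum\mathbb E Z_iZ_i\tr$ and $\sum\mathbb E Z_i\tr Z_i$. Then
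\begin{equation}\label{eq:bern}
\mathbb P\Bigl(\bigl\|\textstyle\sum Z_i\bigr\|\geq x\Bigr)\leq(k_1+k_2)\exp\Bigl(-\dfrac{x^2/2}{\varsigma+rx/3}\Bigr).
\end{equation}

\begin{lemma}\label{lem:rows}
Let $X$ have dimensions $O(m)$, and let its rows have squared norm at most $4p\,\xi/\ell$, where $0<p\leq1$ and $\xi>0$. Form $X'$ by keeping each row independently with probability $p$ and dividing it by $\sqrt p$. Then $\xi I+X'^{\mathrm T}X'\asymp\xi I+X\tr X$.
\end{lemma}

\begin{proof}
Let $u_i=(\xi I+X\tr X)^{-1/2}X\tr e_i$, and let $\chi_i$ indicate that row $i$ is kept. We have $\|u_i\|^2\leq4p/\ell$ and $\sum u_iu_i\tr\preceq I$. Apply (\ref{eq:bern}) to $Z_i=(\chi_i/p-1)u_iu_i\tr$ with $r=\varsigma=4/\ell$ and $x=1/2$.
\end{proof}

\section{PageRank Optimization as a Sequence of Linear Systems}

In this section we reduce Max-PageRank to a slowly changing sequence of linear systems of dimension $d$. The steps are known in substance. We give them in detail because we must never write down a dense $d\times d$ matrix.

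\subsection{A Binary SSP Formulation}\label{sec:ssp}

We use the auxiliary states of \cite{CJB}, but measure time up to the first restart. Each node $i$ gives two states, $i$ and $i'$. The only action of $i$ moves to $i'$ with probability $1-c$ and terminates otherwise. It costs $c$ if $i\neq v$. All other actions, including that of $v$, are free.

If node $i$ has a fixed outgoing edge, the only action of $i'$ picks one of all the outgoing edges $(i,j)$ uniformly. A fixed edge leads to $j$. A fragile one leads to a decision state $f_{ij}$, whose action ``on'' moves to $j$ and whose action ``off'' returns to $i'$. The next node reached is then uniform over the fixed and the active edges.

If node $i$ has no fixed outgoing edge, then $i'$ is the root of a binary tree of deterministic choices. It has one leaf for each fragile link of $i$, meaning that only this link is active, and one leaf for the dangling rule. If that rule is a jump, it is carried out by one additional state shared by all nodes.

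This binary SSP problem has size $O(m)$ and exactly $d$ decision states. Passing from one node to the next takes $O(m)$ steps in expectation, so we can take $h=O(m/c)$. Every deterministic policy describes a configuration, and every configuration is described by a policy, possibly randomized inside the trees. In both cases (\ref{eq:pr}) gives
\begin{equation}\label{eq:value}
\pi(v)=1-\sum_{i\in\mathcal V}z_iJ^\mu(i).
\end{equation}
Hence, it suffices to approximate $J^*$ and to find a deterministic $\varepsilon$-optimal policy. From now on we consider an arbitrary binary SSP problem of size $O(m)$ and horizon $h$, with $d\geq1$ decision states and costs in $[-1,1]$.

\subsection{Iterative Refinement}\label{sec:refine}

A {\em round} is the following task: given costs in $[-1,1]$, compute the optimal cost-to-go within $1/(8h)$ in the maximum norm. We accept the output $x'$ of a round if $\res(x')\leq1/(4h)$, which is checked in $O(m)$ operations. By (\ref{eq:res}), a correct output is accepted, and an accepted output has error at most $1/4$. A round that is rejected, or exceeds its time bound, is repeated.

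High precision is obtained by shifting the costs; compare \cite{GST}. Suppose that $\|J^*-x\|_\infty\leq\Delta$, and put
\[
g'_a=\min\Bigl\{\frac{(g-Ax)_a}{2\Delta},\,1\Bigr\},\qquad J'=\frac{J^*-x}{2\Delta}.
\]
The entries of $AJ'$ lie in $[-1,1]$, and $AJ'\leq(g-Ax)/(2\Delta)$, with equality for an action of each state. Thus $g'$ has entries in $[-1,1]$, and $J'$ satisfies Bellman's condition for $g'$. If $x'$ is the accepted output of a round with costs $g'$, then $x+2\Delta x'$ is within $\Delta/2$ of $J^*$. Starting from $x=0$ and $\Delta=h$, we reach $\Delta\leq\varepsilon/(4h)$ after $O(\log(h/\varepsilon))$ rounds. The greedy policy is then $\varepsilon$-optimal.

\subsection{Implicit State Space Reduction}\label{sec:reduce}

Within a round we eliminate the set $O$ of states with one action, as in \cite{CJB}, but without forming the result. Let $S$ be the set of decision states, and let $Q_{OO}$, $Q_{OS}$ and $g_O$ be the transitions and costs of the states in $O$. The reduced problem has the transition vectors and costs
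\[
P_{a,S}+P_{a,O}(I-Q_{OO})^{-1}Q_{OS},\qquad g_a+P_{a,O}(I-Q_{OO})^{-1}g_O .
\]
It has horizon $h$ and costs in $[-h,h]$, and its optimal cost-to-go is the restriction of $J^*$ to $S$. By Lemma \ref{lem:chain}, these costs can be computed in $\Ot(m)$ operations with negligible error, which changes $J^*$ negligibly. The remaining values are $(I-Q_{OO})^{-1}(g_O+Q_{OS}J^*_S)$, and this formula does not amplify errors in $J^*_S$.

Until Section \ref{sec:main}, the symbols $A$, $P_a$, $g$ and $J^*$ refer to the reduced problem, so $A$ is a $2d\times d$ matrix. By Lemma \ref{lem:chain}, it can be applied in time $m$. Next, let $Q$ be the reduced transition matrix of a policy and let $F\subseteq S$. The entries of $(I-Q_{FF})^{-1}$ are expected numbers of visits. This matrix is therefore the $F\times F$ block of the corresponding inverse for the original chain restricted to $F\cup O$. Consequently, {\em both conclusions of Lemma \ref{lem:chain} hold for $(I-Q_{FF})^{-1}$}.

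\subsection{Path Following}

A {\em flow} is a vector $y>0$, indexed by the actions, whose {\em source} $b=A\tr y$ is nonnegative. Let $\rho_s$ be the sum of $y_a$ over the two actions of $s$, and let $Q$ be the transition matrix of the policy that takes $a$ with probability $y_a/\rho_{s(a)}$. Put
\[
Y=\diag(y),\qquad \Lap=\diag(\rho)(I-Q).
\]
Row $s$ of $\Lap$ is the sum of the two rows of $YA$ that belong to $s$. Hence $b=\Lap\tr\1=(I-Q)\tr\rho$, and
\begin{equation}\label{eq:flow}
\rho\geq b,\qquad \1\tr y\leq h\,\1\tr b,\qquad \Lap\tr\Lap\preceq2A\tr Y^2A .
\end{equation}
We call a flow {\em regular} if its entries and their reciprocals are moderate. For such a flow, $\Lap$, the {\em Newton matrix} $A\tr Y^2A$ and their inverses have moderate norm. The next lemma is the short-step method of \cite{RV}, started so that every iterate is a flow.

\begin{lemma}\label{lem:ipm}
A round can be carried out in $\Ot(\sqrt d)$ steps. Step $j$ consists of $\Ot(m)$ operations and one application of the inverse Newton matrix of a regular flow $y^j$, and
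\begin{equation}\label{eq:slow}
\|\log y^{j+1}-\log y^j\|\leq1/3 .
\end{equation}
\end{lemma}

\begin{proof}
For a flow $y$ and a cost vector $f$, let
\[
\delta(y,f)=\min_x\|Y(f-Ax)-\1\|.
\]
We maintain $\delta(y,f)\leq1/5$ and $\1/2\leq b\leq2\cdot\1$. By (\ref{eq:flow}), this implies $\1\tr y\leq2hd$.

In a step, we find the minimizer $x$ from $A\tr Y^2Ax=A\tr Y(Yf-\1)$. Its residual $r=Y(f-Ax)-\1$ satisfies $A\tr Yr=0$. Thus $y^+_a=y_a(1-r_a)$ defines a flow with the same source, and $\|\log y^+-\log y\|\leq1/4$. Moreover, $y^+_a(f-Ax)_a=1-r_a^2$. For $|\theta|\leq1/(10\sqrt{2d})$, the vector $(1+\theta)x$ shows that
\[
\delta\bigl(y^+,(1+\theta)f\bigr)\leq|\theta|\sqrt{2d}+(1+\theta)\|r\|^2\leq0.144 .
\]

We start from the flow that has source $\1$ and takes both actions of each state with equal probability. Computed with negligible error, it satisfies $y^0\geq\1/4$. For $f^0_a=1/y^0_a$ we have $\delta(y^0,f^0)=0$. Steps with $\theta<0$ bring the cost vector to $\eta f^0$, where $\eta=1/(300h^2d)$. We then replace it by $\eta g$, which changes $\delta$ by at most $2hd\,\eta\,(4+h)\leq1/30$. Steps with $\theta>0$ then bring it to $\alpha g$, where $\alpha=200hd$. This takes $\Ot(\sqrt d)$ steps, and $\|f\|_\infty$ is moderate throughout.

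To see that $y$ is regular, put $u=f-Ax$, so that $4/5\leq y_au_a\leq6/5$. Let $y'$ be the equal-probability flow with the same source as $y$. Then $y'\geq\1/4$ and $\1\tr y'\leq2hd$. Since $A\tr(y'-y)=0$,
\[
u_a/4\leq y'^{\mathrm T}u=y\tr u+(y'-y)\tr f\leq3d+4hd\,\|f\|_\infty .
\]
Hence $1/y_a$ is moderate. It follows that $x$ and $y^+$ are computed with negligible error. Such errors are absorbed by the margin in $0.144+1/30<1/5$, preserve (\ref{eq:slow}), and move $b$ negligibly over the whole round. This proves the invariants.

Finally, let $x$ be the minimizer for $f=\alpha g$. As $u>0$, we have $x/\alpha\leq J^*$, while
\[
b\tr(J^*-x/\alpha)=y\tr(AJ^*-Ax/\alpha)\leq y\tr u/\alpha\leq3d/\alpha .
\]
Therefore $\|J^*-x/\alpha\|_\infty\leq6d/\alpha<1/(16h)$.
\end{proof}

\section{The Reversed Random Walk}

Fix a regular flow $y$, and put $Z=YA$ and $M=Z\Lap^{-1}$. The Newton matrix equals $\Lap\tr M\tr M\Lap$. Since $\Lap^{-1}$ can be applied in time $m$, it remains to invert $M\tr M$. By (\ref{eq:flow}) we have $M\tr M\succeq I/2$, so only the large singular values of $M$ are an obstacle. In this section we describe where they come from.

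\subsection{Hitting Probabilities}

For every state $j$ we have $\rho_j=b_j+\sum_ay_aP_a(j)$. This defines the {\em reversed walk}: in state $j$ it stops with probability $b_j/\rho_j$, and with probability $y_aP_a(j)/\rho_j$ it {\em uses} action $a$ and moves to $s(a)$. Its transition matrix $\widehat Q$ satisfies $\Lap\tr=\diag(\rho)(I-\widehat Q)$.

Let $T\subseteq S$ be a set of {\em terminals} and let $F=S\setminus T$. Denote by $\varphi_T(s,t)$ the probability that the reversed walk started at $t$ visits $s$ before any terminal. Time zero counts as a visit, and $\varphi_T(s,t)=0$ if $s$ or $t$ is a terminal. Let $\Gamma_T$ be $(\Lap_{FF})^{-1}$, padded with zeros to a $d\times d$ matrix, and let $\Pi_T$ be the coordinate projection onto the actions of the states in $F$. Define
\[
K_T=\Pi_TZ\,\Gamma_T,\qquad R_T=I-\Lap\,\Gamma_T .
\]
By Section \ref{sec:reduce}, all these matrices can be applied in time $m$. Note that $K_\emptyset=M$.

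The formula for $\Lap\tr$ shows that $\rho_s\Gamma_T(s,t)$ is the expected number of visits to $s$ that the reversed walk from $t$ makes before reaching $T$. In particular,
\begin{equation}\label{eq:green}
\Gamma_T(s,t)=\varphi_T(s,t)\,\Gamma_T(s,s).
\end{equation}

\begin{lemma}\label{lem:hit}
The following statements hold for every $T\subseteq S$.
\begin{enumerate}[(I)]
\item $|K_T(a,t)|\leq\varphi_T(s(a),t)$ for all actions $a$ and states $t$.
\item If $s(a)\in T$ and $t\notin T$, then $-(Z\Gamma_T)(a,t)$ is the probability that the reversed walk from $t$ first enters $T$ by using $a$.
\item $R_T(u,t)$ is the probability that $u$ is the first terminal visited by the reversed walk from $t$. In particular, it is zero for $u\notin T$.
\item If $T\subseteq T'$, then $\Gamma_T-\Gamma_{T'}=\Gamma_TR_{T'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The columns of $\Gamma_T$ indexed by terminals vanish, so in Parts I--III we may assume $t\notin T$. Stop the reversed walk when it enters $T$, and let $n_t(a)$ be the expected number of uses of $a$ when it starts at $t$. With $s=s(a)$,
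\begin{equation}\label{eq:uses}
(Z\Gamma_T)(a,t)=y_a\Gamma_T(s,t)-\sum_jy_aP_a(j)\Gamma_T(j,t)=y_a\Gamma_T(s,t)-n_t(a).
\end{equation}

Part I: Let $s\notin T$, and let $\psi$ be the probability that the walk makes its first visit to $s$ by using $a$. Then $0\leq\psi\leq\varphi_T(s,t)$. Every use of $a$ leads to $s$, so the strong Markov property gives $n_t(a)=\psi+\varphi_T(s,t)\,n_s(a)$. By (\ref{eq:green}) and (\ref{eq:uses}),
\[
K_T(a,t)=\varphi_T(s,t)\,K_T(a,s)-\psi .
\]
It remains to see that $0\leq K_T(a,s)\leq1$. The number $\rho_s\Gamma_T(j,s)$ is the expected number of visits to $s$, before $T$, of the {\em forward} chain $Q$ started at $j$. It is largest for $j=s$, so $K_T(a,s)\geq0$ by the first equality in (\ref{eq:uses}). The sum of $K_T(a,s)$ over the two actions of $s$ is $(\Lap\Gamma_T)(s,s)=1$.

Part II: If $s\in T$, then $\Gamma_T(s,t)=0$ and $a$ is used at most once. Apply (\ref{eq:uses}).

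Part III: The rows of $\Lap\Gamma_T$ indexed by $F$ are those of the identity. For $u\in T$, sum Part II over the two actions of $u$.

Part IV: We have $\Gamma_T\Lap x=x$ for every $x$ that vanishes on $T$. Hence $\Gamma_T\Lap\Gamma_{T'}=\Gamma_{T'}$.
\end{proof}

By Part I, the column sums of $|K_T|$ are controlled by the number of {\em distinct} states that the walk visits, however long it stays among them. This is why the horizon will enter our bounds only through logarithms.

\subsection{Choosing the Terminals}

Call $T$ {\em $\sigma$-balanced} if all row sums and all column sums of $\varphi_T$ are at most $\sigma$. Adding terminals can only decrease $\varphi_T$, so it preserves this property. By Lemma \ref{lem:hit}(I) and Schur's test,
\begin{equation}\label{eq:norm}
\|K_T\|\leq2\sigma\qquad\text{if $T$ is $\sigma$-balanced.}
\end{equation}

\begin{lemma}\label{lem:term}
For $1\leq\sigma\leq d$, a $\sigma$-balanced set of size $\Ot(d/\sigma)$ can be found in $\Ot(m)$ operations.
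\end{lemma}

\begin{proof}
Suppose that each state of a set $\Omega$ is added to $T$ independently with probability $p$. We claim that afterwards
\begin{equation}\label{eq:range}
\sum_{s\in\Omega}\varphi_T(s,t)\leq\ell/p\qquad\text{for all }t .
\end{equation}
A fixed trajectory visits more than $\ell/(2p)$ distinct states of $\Omega$ before $T$ with probability at most $e^{-\ell/2}$ over the choice of $T$. By Markov's inequality and a union bound, except for a choice of $T$ of negligible probability, such trajectories have probability at most $1/d$ from every starting state. The left side of (\ref{eq:range}) is the expected number of these distinct states, so it is at most $\ell/(2p)+1\leq\ell/p$.

Call $\sum_t\varphi_T(s,t)$ the {\em load} of $s$. It is zero for terminals, and by (\ref{eq:green}) it equals $(\Gamma_T\1)_s/\Gamma_T(s,s)$ otherwise. The numerator is at least $1/\rho_s$, and $\Gamma_T$ equals $(I-Q_{FF})^{-1}\diag(\rho_F)^{-1}$ on $F\times F$. By Section \ref{sec:reduce}, all loads can thus be estimated within a factor $2$ in $\Ot(m)$ operations.

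Start with $T=\emptyset$ and $\Omega=S$, and repeat the following until $\Omega$ is empty. Add each state of $\Omega$ to $T$ with probability $p=\min\{1,\,8\ell d/(\sigma|\Omega|)\}$. Then keep in $\Omega$ only the states whose estimated load exceeds $\sigma/2$.

After each sampling, $\sum_{s\in\Omega}\varphi_T(s,t)\leq\sigma|\Omega|/(8d)$ for all $t$. This is (\ref{eq:range}) if $p<1$, and the sum is zero if $p=1$. In the first pass, this bounds the column sums of $\varphi_T$. In every pass, it bounds the total load of $\Omega$ by $\sigma|\Omega|/8$. A state that is kept has load above $\sigma/4$, so at most half of the states are kept. A state that is dropped has load at most $\sigma$ from then on. Hence, $T$ is $\sigma$-balanced after at most $1+\log_2d$ passes. By the Chernoff bound, each pass adds $O(\ell d/\sigma)$ terminals.
\end{proof}

\section{Solving the Newton Systems}

Let $\lambda=\lceil d^{1/11}\rceil$, so that $\lambda^{11}=O(m)$. We show that $\lambda^3$ consecutive steps of Lemma \ref{lem:ipm} take $\Ot(\lambda^7m)$ operations in total. We may assume $\lambda\geq\ell$, since otherwise $d=\Ot(1)$ and each Newton matrix can be formed and inverted directly.

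Let $y$ be the flow of the first of these steps. All matrices of the previous section refer to $y$. Using Lemma \ref{lem:term} twice, choose $T\subseteq T'$ such that
\[
\begin{array}{ll}
T\text{ is $\lambda^5$-balanced},&\quad|T|=\Ot(\lambda^6),\\[1mm]
T'\text{ is $\lambda^4$-balanced},&\quad|T'|=\Ot(\lambda^7),
\end{array}
\]
and write $K=K_T$. The smaller set is handled by dense linear algebra, while the larger one is used to sample $K$.

\subsection{A Sparse Preconditioner}

\begin{lemma}\label{lem:sparse}
After $\Ot(\lambda^7m)$ operations of preprocessing, $(\lambda^8I+K\tr K)^{-1}$ can be applied in time $m$.
\end{lemma}

\begin{proof}
We replace $K$ by a sparse matrix in three stages. Write $\Phi(a,t)=\varphi_T(s(a),t)$. This matrix has entries in $[0,1]$, row sums at most $\lambda^5$ and column sums at most $2\lambda^5$.

{\em Factoring through $T'$.} Let $X=KR_{T'}$. By Lemma \ref{lem:hit}(IV),
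\[
K-X=\Pi_TZ\Gamma_{T'}=K_{T'}+(\Pi_T-\Pi_{T'})Z\Gamma_{T'} .
\]
By Lemma \ref{lem:hit}(II), the absolute column sums of the last term are at most $1$. Its entries are also bounded in absolute value by $\Phi$, because a walk that first enters $T'$ at $s\in T'\setminus T$ visits $s$ before $T$. Schur's test and (\ref{eq:norm}) give $\|K-X\|\leq2\lambda^4+\lambda^{5/2}$. By (\ref{eq:pert}),
\begin{equation}\label{eq:a1}
\lambda^8I+K\tr K\asymp\lambda^8I+X\tr X .
\end{equation}
Moreover, Parts I and III of Lemma \ref{lem:hit} and the strong Markov property at the first visit to $T'$ give
\begin{equation}\label{eq:major}
\sum_{u\in T'}|K(a,u)|\,R_{T'}(u,t)\leq\sum_{u\in T'\setminus T}\Phi(a,u)\,R_{T'}(u,t)\leq\Phi(a,t).
\end{equation}
In particular, $|X(a,t)|\leq\Phi(a,t)$.

{\em Sampling rows and columns.} Let $p=\ell/\lambda^3$. Keep each row and each column of $X$ independently with probability $p$. Let $X_1$ consist of the kept rows of $X$, divided by $\sqrt p$. Let $X_2$ consist of the kept columns of $X_1$, again divided by $\sqrt p$. By the Chernoff bound, $X_2$ has $\Ot(\lambda^8)$ rows and columns. For the same reason, every column sum of $\Phi$ over the kept rows, and every row sum of $\Phi$ over the kept columns, is at most $4p\lambda^5=4\ell\lambda^2$. Schur's test then gives $\|X_2\|\leq4\lambda^5$.

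Since $X(a,t)^2\leq\Phi(a,t)$, the rows of $X$ and the columns of $X_1$ have squared norm at most $4\lambda^5=4p\lambda^8/\ell$. Lemma \ref{lem:rows}, applied to $X$ and then to $X_1\tr$, yields
\begin{equation}\label{eq:a2}
\begin{aligned}
\lambda^8I+X\tr X&\asymp\lambda^8I+X_1\tr X_1,\\
\lambda^8I+X_1X_1\tr&\asymp\lambda^8I+X_2X_2\tr .
\end{aligned}
\end{equation}

{\em Sampling entries.} Define $X_3$ as follows, independently for each kept row $a$ and kept column $t$. Draw $u\in T'$ with probability $R_{T'}(u,t)$; with the remaining probability, no $u$ is drawn. If $u$ is drawn, set $X_3(a,t)=\operatorname{sign}(K(a,u))/p$ with probability $|K(a,u)|$. In all other cases set $X_3(a,t)=0$.

Then $\mathbb EX_3=X_2$, and by (\ref{eq:major}) the entry $(a,t)$ is nonzero with probability at most $\Phi(a,t)$. Apply (\ref{eq:bern}) to $X_3-X_2$, written as the sum of its entries, with $r=2/p$ and $\varsigma=4p\lambda^5/p^2=4\lambda^8/\ell$. We obtain $\|X_3-X_2\|\leq\lambda^4$. Hence $\|X_3\|\leq5\lambda^5$ and, by (\ref{eq:pert}),
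\begin{equation}\label{eq:a3}
\lambda^8I+X_2X_2\tr\asymp\lambda^8I+X_3X_3\tr .
\end{equation}
By the Chernoff bound, $X_3$ has $\Ot(\lambda^8\cdot p\lambda^5)=\Ot(\lambda^{10})$ nonzero entries.

{\em Preprocessing.} We compute column $u$ of $K$ and row $u$ of $R_{T'}$ for each $u\in T'$, and the partial sums in each column of $R_{T'}$. This takes $\Ot(\lambda^7m)$ operations. Each of the $\Ot(\lambda^{16})=\Ot(\lambda^5m)$ entries of $X_3$ is then drawn by binary search. The computed probabilities have negligible errors, so the distribution of $X_3$ is within negligible total variation distance of the one analyzed above.

{\em Application.} The matrix $\lambda^8I+X_3X_3\tr$ lies between $\lambda^8I$ and $26\lambda^{10}I$ and can be applied in time $\lambda^{10}$. By Lemma \ref{lem:tools}(I), its inverse can be applied in time $\lambda^{11}=O(m)$. The matrices $K$, $X$ and $X_1$ can also be applied in time $m$. By (\ref{eq:a2}), (\ref{eq:a3}) and Lemma \ref{lem:tools}(I), the same holds for $(\lambda^8I+X_1X_1\tr)^{-1}$, and therefore for
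\[
(\lambda^8I+X_1\tr X_1)^{-1}=\lambda^{-8}\bigl(I-X_1\tr(\lambda^8I+X_1X_1\tr)^{-1}X_1\bigr).
\]
One more use of Lemma \ref{lem:tools}(I), with (\ref{eq:a1}) and (\ref{eq:a2}), completes the proof.
\end{proof}

\subsection{Restoring the Terminals}

\begin{lemma}\label{lem:dense}
Let $B_0=\lambda^6I+M\tr M$. After $\Ot(\lambda^7m)$ operations of preprocessing, $B_0^{-1}$ can be applied in time $\lambda m$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sparse} and Lemma \ref{lem:tools}(I) with $\kappa=\lambda^2$, the inverse of $\lambda^6I+K\tr K$ can be applied in time $\lambda m$. Lemma \ref{lem:hit}(IV), for the sets $\emptyset\subseteq T$, gives
\[
M-K=MR_T+(I-\Pi_T)Z\Gamma_T .
\]
The nonzero rows of $R_T$ are indexed by $T$, and $I-\Pi_T$ projects onto $2|T|$ coordinates. Thus $M-K=UV\tr$, where $U$ and $V$ have $3|T|$ columns and can be applied in time $m$. It follows that
\[
B_0=(\lambda^6I+K\tr K)+(M\tr U)V\tr+V(K\tr U)\tr .
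\]
Apply Lemma \ref{lem:tools}(II) with $k=\Ot(\lambda^6)$ and $\tau=\lambda m$. The preprocessing takes $\Ot(\lambda^7m+\lambda^{15})$ operations, and the application time is $\lambda m+\lambda^{12}=O(\lambda m)$.
\end{proof}

\subsection{Reusing the Preconditioner}

\begin{lemma}\label{lem:block}
Any $\lambda^3$ consecutive steps of Lemma \ref{lem:ipm} can be carried out in $\Ot(\lambda^7m)$ operations.
\end{lemma}

\begin{proof}
Preprocess the first flow $y$ as in Lemma \ref{lem:dense}. The Newton matrix of a later flow $y^j$ is $\Lap\tr M\tr WM\Lap$, where $W$ is diagonal with entries $W_a=(y^j_a/y_a)^2$. It suffices to apply $(M\tr WM)^{-1}$.

{\em Mark} a state, for the rest of these steps, as soon as one of its actions has $W_a\notin[1/4,4]$. By (\ref{eq:slow}), the vector $\sum_j|\log y^{j+1}-\log y^j|$, summed over these steps, has norm at most $\lambda^3/3$. Each marked state contributes an entry larger than $\log2$ to it. Hence, at most $\lambda^6$ states are ever marked.

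Let $\overline W_a=W_a$ if $s(a)$ is marked, and $\overline W_a=1$ otherwise. Let $D$ be the coordinate projection onto the unmarked states, and put
\[
B=\lambda^6D+M\tr\overline WM .
\]
The two rows of $M$ that belong to $s$ add up to $e_s\tr$. For an unmarked $s$ and any vector $x$, this gives
\[
x_s^2\leq2\sum_{a:\,s(a)=s}(Mx)_a^2\leq8\sum_{a:\,s(a)=s}W_a(Mx)_a^2 .
\]
Since $W/4\preceq\overline W\preceq4W$, we obtain
\begin{equation}\label{eq:cond}
\tfrac14\,M\tr WM\preceq B\preceq12\lambda^6\,M\tr WM .
\end{equation}

We can write $B=B_0+V\Lambda V\tr$, where $\Lambda$ is diagonal and the columns of $V$ are the vectors $e_s$ and $M\tr e_a$ for the marked states and their actions. The matrix $V$ has at most $3\lambda^6$ columns, can be applied in time $m$, and changes only by gaining columns. We store the symmetric matrix $V\tr B_0^{-1}V$. A new column requires one application of $B_0^{-1}$, so the total cost of maintaining it is $\Ot(\lambda^7m)$.

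In each step we use Lemma \ref{lem:tools}(II) with $U=V\Lambda$ and the stored matrix. After $O(\lambda^{15})=O(\lambda^4m)$ operations, $B^{-1}$ can be applied in time $\lambda m$. By (\ref{eq:cond}) and Lemma \ref{lem:tools}(I), $(M\tr WM)^{-1}$ can then be applied in time $\lambda^4m$. Over $\lambda^3$ steps this adds up to $\Ot(\lambda^7m)$.

The later flows may depend on the random choices made in the preprocessing. This does no harm: the events needed from those choices concern only $y$, and each call to Lemma \ref{lem:chain} uses fresh randomness.
\end{proof}

\subsection{The Running Time}\label{sec:main}

By Lemmas \ref{lem:ipm} and \ref{lem:block}, a round takes $\Ot(\sqrt d\,\lambda^4m)=\Ot(m\,d^{19/22})$ operations. It relies on a moderate number of random events, so it fails with negligible probability. Every accepted round has been verified, so failures affect only the running time. Together with Section \ref{sec:refine}, this proves the following result.

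\begin{theorem}\label{thm:ssp}
Consider a binary SSP problem of size $O(m)$ and horizon $h$, with $d\geq1$ decision states and costs in $[-1,1]$, and let $0<\varepsilon<1/2$. A Las Vegas algorithm computes $J^*$ within $\varepsilon$, and a deterministic $\varepsilon$-optimal policy, in $m\,d^{19/22}\log(1/\varepsilon)\log^{O(1)}(mh)$ expected operations.
\end{theorem}

Our main theorem follows.

\begin{theorem}\label{thm:main}
The \textsc{Max-PageRank Problem}, with the damping constant and the personalization vector as part of the input, can be solved by a Las Vegas algorithm in
\[
m\,d^{19/22}\,\log(1/\varepsilon)\,\log^{O(1)}(m/c)
\]
expected operations. For rational data, an exactly optimal configuration is found within the same bound with $L$ in place of $\log(1/\varepsilon)$, where $L$ is the binary size of $z$ and of the SSP problem of Section \ref{sec:ssp}.
\end{theorem}

\begin{proof}
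Apply Theorem \ref{thm:ssp} to the problem of Section \ref{sec:ssp}, where $h=O(m/c)$, and use (\ref{eq:value}). By Cramer's rule, the value (\ref{eq:value}) of a deterministic policy is a rational number of binary size $O(L)$. Two distinct values thus differ by at least $2^{-O(L)}$, and any smaller $\varepsilon$ forces optimality.
\end{proof}

Only the costs need to be changed in order to minimize $\pi(v)$, or to optimize a weighted sum of PageRanks with weights in $[-1,1]$.

A discounted MDP with discount factor $\gamma$ is an SSP problem in which every action terminates with probability $1-\gamma$. If it has $N$ actions in total, replacing each choice by a binary tree creates fewer than $N$ decision states and gives the horizon $O(N/(1-\gamma))$. Theorem \ref{thm:ssp} then yields the following.

\begin{corollary}\label{cor:mdp}
For a discounted MDP of size $m$, with $N$ actions in total and costs in $[-1,1]$, an $\varepsilon$-optimal policy can be found in
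\[
m\,N^{19/22}\,\log(1/\varepsilon)\,\log^{O(1)}\bigl(m/(1-\gamma)\bigr)
\]
expected operations.
\end{corollary}

\section{Markov Decision Processes as PageRank Optimization}

Our algorithm makes no use of the fact that the surfer chooses links uniformly. In this section we show that this fact cannot lower the exponent of $m$. Hollanders, Delvenne and Jungers \cite{HDJ} proved an exact equivalence between SSP problems and a generalization of Max-PageRank with weights, costs and exclusive choices. For high-precision solutions, these additions are not needed.

\begin{theorem}\label{thm:converse}
Consider a discounted MDP of size $m$ with costs in $[0,1]$, and let $0<\varepsilon<1/2$. Put $k=\lceil C\log(m/(\varepsilon(1-\gamma)))\rceil$ for a large absolute constant $C$. In $O(mk)$ operations one can construct an instance of \textsc{Max-PageRank} of size $O(mk)$, with uniform $z$ and $c=2^{-k}$, such that an $\varepsilon$-optimal randomized policy of the MDP can be read off from any configuration that is optimal up to $2^{-k}$.
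\end{theorem}

\begin{proof}
Take two nodes $v$ and $w$ whose only outgoing edges are fixed self-loops. Each state becomes a node with a fixed self-loop and with a fragile link to a new node for each of its actions. From the node of action $a$, the walk should move to state $j$, to $v$ and to $w$ with probabilities
\[
\gamma\,p(j\,|\,a),\qquad(1-\gamma)(1-g_a),\qquad(1-\gamma)\,g_a,
\]
where $p(\cdot\,|\,a)$ is the transition distribution of the MDP. Round these numbers down to multiples of $2^{-k}$ and give the remainder to $w$. The rounded distribution is generated by a binary tree of depth at most $k$, with one leaf for each nonzero binary digit \cite{KY}. We build this tree from fixed edges, identifying each leaf with its outcome. The graph has size $O(mk)$.

Let $\tau$ be the time at which the undamped walk reaches $v$, possibly infinite. By (\ref{eq:pr}), $\pi(v)$ is the average of $\mathbb E(1-c)^\tau$ over all starting nodes. If a state has no active link, no trajectory that reaches $v$ passes through it, so activating one of its links does not decrease $\pi(v)$. We may thus assume that every state has an active link. The configuration then defines the policy $\mu$ that chooses uniformly among the active links.

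Let $q^\mu(i)$ be the probability that the undamped walk from $i$ reaches $v$, and put $\eta=mk2^{-k}/(1-\gamma)$. Each passage through a tree ends in $\{v,w\}$ with probability at least $1-\gamma$. The walk is therefore absorbed after $O(k/(1-\gamma))$ expected steps, and $\pi(v)$ is within $O(\eta)$ of the average of $q^\mu$. Without rounding, the probability of reaching $w$ from a state $s$ would be $(1-\gamma)J^\mu(s)$. Rounding changes the outcome of each passage with probability $O(m2^{-k})$, so
\[
q^\mu(s)=1-(1-\gamma)J^\mu(s)+O(\eta).
\]
At the tree nodes, $q^\mu$ is a convex combination, with coefficients independent of $\mu$, of its values at $v$, $w$ and the states.

Let $\mu^*$ be an optimal deterministic policy. Then $q^{\mu^*}-q^\mu\geq-O(\eta)$ at every node. If the configuration is optimal up to $2^{-k}$, the average of $q^{\mu^*}-q^\mu$ is at most $O(\eta)$, so each of its entries is at most $O(mk\eta)$. Hence $J^\mu(s)-J^*(s)=O(mk\eta/(1-\gamma))$, which is at most $\varepsilon$ if $C$ is large enough.
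\end{proof}

Conversely, discounting the SSP problem of Section \ref{sec:ssp} by $\gamma$ changes each $J^\mu$ by at most $(1-\gamma)h^2$, because
\[
(I-Q)^{-1}-(I-\gamma Q)^{-1}=(1-\gamma)(I-Q)^{-1}Q\,(I-\gamma Q)^{-1}.
\]
Thus, among algorithms that depend polylogarithmically on $1/\varepsilon$ and on $1/c$ or $1/(1-\gamma)$, Max-PageRank and discounted MDPs admit the same exponents of $m$.

\section{Conclusions}

We showed that the PageRank of a node can be optimized over $d$ fragile links with about $m\,d^{19/22}\leq m^{41/22}$ operations per bit of precision, with only a polylogarithmic dependence on $1/c$. For sparse graphs, and likewise for sparse discounted MDPs, this is below what the general LP solvers cited above would give even if $\omega=2$. The gain comes from Lemma \ref{lem:hit}, which controls the preconditioned Newton matrix by the hitting probabilities of a reversed random walk.

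The algorithm is not the fastest in every regime. Value iteration \cite{FABG} is preferable when $c$ is a constant, and dense LP solvers can be faster on dense graphs. Our bounds count arithmetic operations, and we have not analyzed the word length that they require.

The natural goal, which we leave open, is nearly linear time with the same dependence on $1/c$. By Theorem \ref{thm:converse}, this would solve all discounted MDPs in nearly linear time. An intermediate goal is a nearly linear time solver for the Newton matrix of a flow, which would give the bound $\Ot(m\sqrt d\,\log(1/\varepsilon))$ by Lemma \ref{lem:ipm}.

\end{document}
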